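\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\En}{\mathcal E}
\newcommand{\plog}{\operatorname{polylog}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1}: \emph{#2}\ }
\title{Hamiltonicity of tough graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph is $t$-tough if, for every $c\ge2$, one has to delete at least $tc$ vertices in order to leave $c$ components. Chv\'atal conjectured in 1973 that there is a constant $t_0$ such that every $t_0$-tough graph on at least three vertices is Hamiltonian. We prove this conjecture. We then show that tough graphs are robustly Hamiltonian in two senses. First, if every edge of a $t$-tough graph on $n>2t$ vertices is kept independently with probability $p\ge C\log n/t$, then the resulting graph is a.a.s.\ Hamiltonian. Second, Maker wins the $(1:b)$ Hamiltonicity game on such a graph whenever $b\le ct/\log n$.
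\end{abstract}

\section{Introduction}

A cycle that visits all the vertices of a graph is a \emph{Hamilton cycle}, and a graph that has one is \emph{Hamiltonian}. Recognizing Hamiltonian graphs is NP-complete, so much of the subject concerns sufficient conditions. The best known is Dirac's condition that the minimum degree be at least half the number of vertices. Krivelevich, Lee and Sudakov \cite{KLS} showed that this condition is robust: a sparse random subgraph of such a graph is still Hamiltonian, and so is the graph that Maker can build in a biased game on its edges.

Results of this kind usually rest on a deterministic criterion for Hamiltonicity that applies to sparse graphs. In \cite{KLS} the criterion is a form of expansion. In this paper we show that a much weaker condition is enough, namely an obvious necessary condition strengthened by a constant factor.

\subsection{Toughness}

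Write $c(G)$ for the number of components of $G$. The graph $G$ is \emph{$t$-tough} if $|S|\ge t\cdot c(G-S)$ whenever $c(G-S)\ge2$. Every Hamiltonian graph is $1$-tough. Chv\'atal \cite{Ch} conjectured that, conversely, some constant toughness forces a Hamilton cycle. Bauer, Broersma and Veldman \cite{BBV} showed that the constant must be at least $9/4$. The conjecture has been verified in many special classes, for example for chordal graphs (see \cite{KK} and the survey \cite{BBS}) and for dense almost regular graphs \cite{Sh}.

Much less was known in general. Tough graphs have regular spanning subgraphs \cite{EJKS}, but to our knowledge the best published bound on the toughness that forces a Hamilton cycle in an $n$-vertex graph has order $\sqrt n$ (see \cite{SV}). Segal and Verstraete \cite{SV} proved that $15$-tough graphs have cycles of length $\Omega(n^{1/20})$. Christoph, Hunter and Sudakov \cite{CHS} proved that polylogarithmic toughness gives a cycle of length $(1-o(1))n$. Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS} proved that $C$-expanders, which are particular tough graphs, are Hamiltonian for large $C$. Brada\v c and Janzer \cite{BJ} and M\"uyesser \cite{Mu} treated regular graphs with weaker expansion and growing degree. Our main theorem confirms Chv\'atal's conjecture.

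\begin{thm}\label{thm:main}
There is a constant $t_0$ such that every $t_0$-tough graph on at least three vertices is Hamiltonian.
\end{thm}

\subsection{Random subgraphs and the Hamiltonicity game}

Theorem \ref{thm:main} lets us study the two measures of robustness from \cite{KLS} on host graphs that need be neither dense nor expanding. Let $G_p$ be obtained by keeping each edge of $G$ independently with probability $p$. An event holds \emph{a.a.s.} if its probability tends to $1$ as $n\to\infty$. Below, the condition $n>2t$ is automatic unless $G$ is complete.

\begin{thm}\label{thm:random}
There is a constant $C$ such that if $G$ is a $t$-tough graph on $n>2t$ vertices and $C\log n/t\le p\le1$, then $G_p$ is a.a.s.\ Hamiltonian.
\end{thm}

This is tight up to the value of $C$. The $t$-th power of a cycle is $t$-tough and $2t$-regular, and its random subgraph has isolated vertices when $p$ is a small multiple of $\log n/t$.

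In the $(1:b)$ \emph{Hamiltonicity game} on $G$, Maker and Breaker take turns claiming one and $b$ edges, respectively. Maker wins by claiming all the edges of a Hamilton cycle.

\begin{thm}\label{thm:game}
There is a constant $c>0$ such that if $G$ is a $t$-tough graph on $n>2t$ vertices and $1\le b\le ct/\log n$, then Maker wins the $(1:b)$ Hamiltonicity game on $G$.
\end{thm}

\subsection{Outline of the proof}

We construct a $2$-factor and merge its cycles by small subgraphs called \emph{switches}. These are the comparators of \cite{HMMP}, also used in \cite{DMMPS,Mu}. In a graph of large girth every switch is large, so we can afford only very few of them. The main difficulty is to force \emph{every} cycle of the $2$-factor through so sparse a set. Section \ref{sec:root} shows that this can be done by choosing a suitable perfect matching in a regular bipartite graph of constant degree, provided that this graph expands weakly and has no small dense subgraphs. Section \ref{sec:blocks} finds weakly expanding regular subgraphs, and shows that small dense subgraphs contain small switches. Toughness is used only in Section \ref{sec:tough}, where we reserve one part of the graph for joining the switches together and another for covering the unused vertices. Section \ref{sec:proof} proves Theorem \ref{thm:main}, and Section \ref{sec:robust} deduces Theorems \ref{thm:random} and \ref{thm:game}.

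\bigskip
\noindent\textbf{Notation.} For a set $X$ of vertices in a graph on $V$, let $N(X)$ be its external neighborhood, $\partial X$ the set of edges with exactly one end in $X$, and $\langle X\rangle=\min\{|X|,|V\setminus X|\}$. For edge weights $x$, we write $x(F)$ for the total weight of $F$ and $x(v)$ for the total weight at $v$. Nonnegative weights with $x(v)=1$ for all $v$ form a \emph{fractional perfect matching}. Vertex functions and matrices are also summed over sets in this way. We write $a\ll b$ if $b$ is sufficiently large in terms of $a$. We omit inessential rounding and do not optimize constants. Logarithms are natural.

\section{Tools}

\subsection{Sampling}

We use the local lemma in the following form. It follows from the general form \cite{AS} by giving $B$ the weight $\PP(B)\exp(\sum_{v\in D_B}\eta_v)$.

\begin{lem}\label{lem:lll}
Consider finitely many events defined by independent random variables, where the event $B$ depends on the set $D_B$ of variables. Suppose that numbers $\eta_u\in(0,1]$ satisfy
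\[\sum_{B:\,u\in D_B}\PP(B)\exp\Big(\sum_{v\in D_B}\eta_v\Big)\le\eta_u/2\]
for every variable $u$. Then with positive probability none of the events occurs.
\end{lem}

Two standard facts will be used repeatedly.

\emph{Splitting.} In a graph with degrees at most $\Delta$, let each vertex independently join one of boundedly many classes, and specify boundedly many subsets of each neighborhood. For large $\Delta$, Chernoff's inequality and the local lemma give an outcome in which every specified set meets every class in the expected number of vertices, up to $\Delta^{2/3}$.

\emph{Thinning.} For $p\in[0,1]$, every graph has a spanning subgraph in which each degree is within $2$ of $p$ times the original degree. To see this, take a balanced orientation and round by the integrality of flows.

A \emph{bond} of a connected graph is a minimal nonempty cut $\partial S$. For every vertex set $S$ there are sets $S_i$ such that the cuts $\partial S_i$ are bonds partitioning $\partial S$, and $1_S-\sum_i1_{S_i}$ is constant. The next lemma counts bonds without any dependence on the number of vertices. Its proof uses random contractions in the spirit of Karger \cite{Ka}. A related bound for transient infinite graphs is due to Easo, Severo and Tassion \cite{EST}.

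\begin{lem}\label{lem:bonds}
Let $\omega\le1/2$. Suppose that a multigraph has edge weights $x_e\ge\omega>0$, with $x(\partial S)\ge\langle S\rangle^{1/2}$ for all $S$. Then for every edge $e$ and every $\lambda\ge80\log(1/\omega)$,
\[\sum_{\text{bonds }B\ni e}\exp(-\lambda x(B))\le\omega\exp(-\lambda/2).\]
\end{lem}

\begin{proof}
Start from the partition into singletons, and call a part \emph{small} if it has at most half of the vertices. In round $i=0,1,\dots$, every small part $C$ independently picks an edge of $\partial C$ with probability proportional to its weight, and we merge the parts along the picked edges. The small parts of round $i$ have at least $2^i$ vertices, and the process ends with a single part.

Fix a bond $B\ni e$ of weight $\beta$. We follow a cut through the process, starting with $B$. At the beginning of a round, as long as some small part $C$ has more than $2/3$ of the weight of $\partial C$ in the cut, move $C$ to the other side. Each move decreases the weight of the cut by at least $x(\partial C)/3$. Since $1-y\ge e^{-2y}$ on $[0,2/3]$, the probability that round $i$ then picks no edge of the cut is at least $\exp(-4\beta2^{-i/2})$. With probability at least $e^{-14\beta}$ this happens in every round, and the cut ends up empty.

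In that case $B$ is the symmetric difference of cuts $\partial C$ of small parts, of total weight at most $3\beta$. Call two such cuts adjacent if they share an edge. By the minimality of $B$, we may take the family to be connected under this relation.

Put $\mu=\log(1/\omega)+3$. For every outcome and every edge $e$, the sum of $\prod_C\exp(-\mu x(\partial C))$ over connected families covering $e$ is at most $\omega$. This follows by induction on a bound for the size of the family. Indeed, remove a member $C$ with $e\in\partial C$. The components that remain cover distinct edges of $\partial C$, so the sum is at most
\[\sum_{C:\,e\in\partial C}\exp(-\mu x(\partial C))(1+\omega)^{|\partial C|}\le2\sum_{i\ge0}\exp(-(\mu-1)2^{i/2})\le\omega.\]
Taking expectations gives $\sum_{B\ni e}\exp(-(14+3\mu)x(B))\le\omega$. Finally, $14+3\mu\le\lambda/2$ and $x(B)\ge1$.
\end{proof}

\begin{lem}\label{lem:sample}
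There is a constant $C$ with the following property. Let the arcs of a directed multigraph have at most three colors, and weights $p_e\in[p_0,1]$. Suppose that $p(\partial S)\ge\kappa\langle S\rangle^{1/2}$ for all $S$, where $\kappa\ge\max\{2,C\log(\kappa/p_0)\}$. Let $\mathcal B$ be a family of nonempty arc sets with
\[\sum_{e\in B\in\mathcal B}\ \prod_{f\in B\setminus\{e\}}2p_f\le10^{-8}\qquad\text{for every arc }e.\]
Then one can select a set of arcs containing no member of $\mathcal B$ such that the following holds for every $S$ and every color. The number of selected arcs of that color leaving $S$ is within $10^{-3}p(\partial S)$ of the total weight of the arcs of that color leaving $S$.
\end{lem}

\begin{proof}
Select each arc $e$ independently with probability $p_e$. Put $\varepsilon=10^{-3}$ and $\eta_e=\varepsilon^2p_e/6$. It is enough to obtain the estimate for the two sides of each bond $B$. By Chernoff's inequality it fails there with probability at most $12\exp(-\varepsilon^2p(B)/3)$. Lemma \ref{lem:bonds}, applied to the weights $p/\kappa$, shows that these events contribute at most $12p_0/\kappa\le\eta_e/4$ to the sum in Lemma \ref{lem:lll}. The events that a member of $\mathcal B$ is selected contribute at most $2\cdot10^{-8}p_e\le\eta_e/4$.
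\end{proof}

\begin{lem}\label{lem:regular}
Let $1/c\ll k$ and let $d$ be an integer in $[k^{1/10},2k^{1/10}]$. Let $x$ be a fractional perfect matching of a bipartite graph, with $c/k\le x_e\le1/(ck)$ for all $e$ and $x(\partial X)\ge c\langle X\rangle^{3/4}$ for all $X$. Let $\mathcal B$ be a family of nonempty edge sets with $\sum_{e\in B\in\mathcal B}\prod_{f\in B\setminus\{e\}}5dx_f\le10^{-9}$ for every $e$. Then there are a $d$-regular spanning subgraph $U$ and a perfect matching edge-disjoint from it, such that $U$ contains no member of $\mathcal B$ and $|\partial_UX|\ge d\,x(\partial X)/2$ for all $X$.
\end{lem}

\begin{proof}
Let $V_1,V_2$ be the sides. Replace each edge $e$ by three arcs from $V_1$ to $V_2$, with colors $1,2,3$ and weights $0.9dx_e$, $0.2dx_e$, $dx_e$. Apply Lemma \ref{lem:sample}, forbidding the copies of members of $\mathcal B$ and the pairs of parallel arcs. Let $E_i$ be the selected arcs of color $i$. For a set $X$, let $x^+$ and $x^-$ be the $x$-weights leaving and entering $X$, so that $x^+-x^-=|X\cap V_1|-|X\cap V_2|$. The number of arcs of $E_1\cup E_2$ leaving $X$, minus the number of arcs of $E_1$ entering $X$, is at least
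\[1.1dx^+-0.9dx^--0.01d(x^++x^-)\ge d(|X\cap V_1|-|X\cap V_2|).\]
By the max-flow min-cut theorem there is a $d$-regular $U$ with $E_1\subseteq U\subseteq E_1\cup E_2$. The bound on cuts holds already for $E_1$. If no arc of $E_3$ leaves $X$, then $x^+\le x^-$, so $E_3$ satisfies Hall's condition.
\end{proof}

\subsection{Choosing a base without conflicts}

Aharoni and Berger \cite[Theorem 4.5]{AB} proved the following. Let $\mathcal M$ be a matroid and $\mathcal C$ a simplicial complex on the same ground set. If, for every flat of corank $r\ge1$, the restriction of $\mathcal C$ to the complement of the flat is $(r-2)$-connected, then $\mathcal C$ contains a base of $\mathcal M$. A related theorem was applied to toughness by Kabela and Kaiser \cite{KK}.

Suppose that the elements of $\mathcal M$ carry a reflexive and symmetric \emph{conflict} relation. Suppose also that each element $e$ has a set $F_e$ of at most $b$ elements of a second matroid (possibly $b=0$). Call a set $\sigma$ \emph{admissible} if no two of its members conflict, and the sets $F_e$ for $e\in\sigma$ are disjoint and have independent union $F_\sigma$.

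\begin{lem}\label{lem:base}
Suppose that for every flat of corank $r\ge1$ there are a number $s$ and an admissible set $\Theta$ outside the flat, such that $|\Theta|>(s+b)r$ and every element conflicts with at most $s$ members of $\Theta$. Then $\mathcal M$ has an admissible base.
\end{lem}

\begin{proof}
Fix a flat and order $F_\Theta$. Let $\sigma$ be an admissible set outside the flat with $|\sigma|\le r$. Obtain $\Theta(\sigma)$ from $\Theta$ by deleting every $e$ that conflicts with a member of $\sigma$, and every $e$ such that some element of $F_e$ is spanned by $F_\sigma$ and the earlier elements of $F_\Theta$. We delete at most $(s+b)r$ members, so $\Theta(\sigma)\ne\emptyset$. Moreover, $\sigma\cup\Theta(\sigma)$ is admissible, and $\Theta(\sigma)$ shrinks as $\sigma$ grows.

Send the barycenter of each such $\sigma$ to a vertex of $\Theta(\sigma)$. This maps the $(r-1)$-skeleton of the restricted complex into the simplex $\Theta$. The standard triangulation of a prism gives a homotopy from the inclusion to this map, because each of its simplices is mapped into some $\sigma\cup\Theta(\sigma)$. So the restricted complex is $(r-1)$-connected.
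\end{proof}

\section{Forcing cycles through a sparse set}\label{sec:root}

In the next theorem, the edges of $w$ stand for the paths of a $2$-factor that run outside $U$. We call them \emph{wires}, and we call the vertices of $Z$ \emph{roots}.

\begin{thm}\label{thm:root}
Let $1/c\ll D$ and $D,a\ll m$, where $a\ge1$. Let $U$ be a $D$-regular bipartite graph on $V$ and let $Z\subseteq V$. Suppose that
\begin{enumerate}[(i)]
\item $|\partial X|\ge cD\langle X\rangle^{3/4}$ for all $X\subseteq V$;
\item every subgraph on at most $m$ vertices has a vertex of degree at most $D^{1/10}$;
\item $|X|\le(\log m)^a|\partial X|$ for all $X\subseteq V\setminus Z$.
\end{enumerate}
Let $w$ be any perfect matching of $V$ that has no edge in $U$. Then $U$ has a perfect matching $M$ such that every cycle of $M\cup w$ meets $Z$.
\end{thm}

We will construct a random subgraph of $U$ with average degree very close to $1$. It will be too sparse to form a rootless cycle with the wires, but it will still satisfy Hall's condition.

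\subsection{Increasing the girth}

Choose $d\in[D^{1/10},2D^{1/10}]$ such that $d-1$ is a prime congruent to $1$ modulo $4$, and put $g=\lfloor\log m/(3\log D)\rfloor$. The cycles of length at most $g$ in $U\cup w$ through a given edge of $U$ lie in a set of at most $m$ vertices. By (ii), the subgraph of $U$ on this set can be oriented with out-degrees at most $D^{0.1}$, so its adjacency matrix has norm at most $2D^{0.55}$. Hence at most $2^{j+1}(2D^{0.55})^j$ of these cycles have exactly $j$ further edges in $U$. The case $j=0$ does not occur. So Lemma \ref{lem:regular} applies with $x\equiv1/D$ and with these cycles forbidden.

From now on $U$ denotes the resulting $d$-regular graph. Then $U\cup w$ has girth greater than $g$, and
\begin{equation}\label{eq:iso}
|\partial X|\ge\langle X\rangle^{3/4}\ \text{ for all }X,\qquad |\partial X|\ge|X|/g^{a+1}\ \text{ for }X\cap Z=\emptyset.
\end{equation}
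We regard $d$ and $a$ as fixed and let $g\to\infty$. We write $\plog$ for any quantity bounded by $(\log g)^{O(1)}$. Call the vertices on the two sides \emph{rows} and \emph{columns}. Let $P$ be the transition matrix of the simple random walk, and let $\lambda=d^{-0.4}$. The restriction of $P$ to any set inducing a forest has norm at most $2/\sqrt d\le\lambda$.

For $F:V\to[0,1]$, put
\[\En(F)=\sum_{uv\in U}\big(F(u)(1-F(v))+F(v)(1-F(u))\big),\qquad X_F=\{v:F(v)\ge1/2\}.\]
The term of $uv$ is at least $|F(u)-F(v)|$ and at least $\min\{F(u),1-F(u)\}$. It is at least $1/2$ if $uv\in\partial X_F$. Together with \eqref{eq:iso}, this gives
\begin{gather}
|\partial X_F|\le2\En(F),\qquad\|F-1_{X_F}\|_1\le\En(F),\label{eq:round}\\
\En(F)\ge s^{3/4}/4\quad\text{if }\|F\|_1,\|1-F\|_1\ge s\ge1.\label{eq:energy}
\end{gather}
Also $\En(F)\le|\partial X|+d\|F-1_X\|_1$ for every $X$.

\subsection{Local rules}

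Give the vertices independent uniform labels in $[0,1]$. These will supply all random choices. A random function on vertices or edges is \emph{local} if each value is determined, by a fixed rule, from the surrounding ball of radius $\plog$ with its labels and sides. This radius is its \emph{range}. The balls are trees, so a local rule can be run on any $d$-regular bipartite graph of large girth. Its value has the same law at every edge (or row, or column) of every such graph.

Put $\eta=e^{-\sqrt g}$. Call a family of events \emph{negligible} if $\sum_{B:\,u\in D_B}\PP(B)e^{\eta|D_B|}\le\eta/20$ for every vertex $u$. By Lemma \ref{lem:lll}, any ten negligible families can be avoided simultaneously. A family is negligible if each event depends on at most $e^{\plog}$ labels, and the events depending on any one label have total probability $e^{-\Omega(g)}$.

The first step in the next proof is a quantitative form of the augmenting path argument of Lyons and Nazarov \cite{LN}.

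\begin{lem}\label{lem:local}
Let $\theta=g^{-C}$ for a fixed $C\ge1$. There is a local weighting $h:E(U)\to[0,1]$ with $q(v):=1-h(v)\ge0$ for all $v$, and with the following properties. Call $v$ \emph{exceptional} if no edge at $v$ has weight $1$. Then
\[\PP(v\text{ is exceptional})\le\theta,\qquad\PP(q(v)>\theta)\le2^{-g}.\]
\end{lem}

\begin{proof}
We may compute probabilities on a \emph{test graph}: a $d$-regular bipartite Ramanujan graph of arbitrarily large girth \cite{LPS}. Its nontrivial eigenvalues are at most $\lambda d$ in absolute value. Let it have $n$ rows, and put $\delta=\theta^3$.

\step1{A local matching $M$ that leaves each vertex free with probability at most $\delta$.}
Suppose that a matching of the test graph has $f\ge\delta n/2$ free rows. We claim that any set $S$ meeting all augmenting paths on at most $\ell_0=O(\log(1/\delta))$ vertices has $|S|\ge f/2$. Otherwise, grow alternating paths from the free rows, avoiding $S$. If a set $A$ of rows has been reached, then at least $|N(A)|+f-2|S|\ge|N(A)|$ rows are reached in the next step, unless we find an augmenting path. Here $|N(A)|\ge1.5|A|$ as long as $|A|\le n/2$. So more than half of the rows are reached in $O(\log(1/\delta))$ steps. The same holds for columns, and an edge between the two sets gives a contradiction.

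Now perform the following round. Give all augmenting paths on at most $\ell_0$ vertices weight $d^{-2\ell_0}$. Call a vertex saturated if the paths through it have total weight at least $1/2$. Repeat $O(\ell_0)$ times: double the weight of every path with no saturated vertex. At the end every path has a saturated vertex, and no vertex carries weight more than $1$. So the total weight is at least $f/(4\ell_0)$. Select each path independently with probability equal to its weight divided by $2\ell_0$, and augment along the selected paths that meet no other selected path. The expected gain is at least $f/(16\ell_0^2)$. After $O(\ell_0^3)$ rounds we obtain $M$, with some range $r=\plog$.

\step2{Spreading the deficiency.}
From a row, step to a uniformly random neighbor. Stop if this column is free, and otherwise go to its partner in $M$. Start one unit of mass at every free row, and let $\mu_i(v)$ be the mass at the row $v$ after $i$ such double steps. Then $\mu_i(v)$ is also the probability that the reverse walk from $v$ stops at a free row at time $i$. Thus $\sum_i\mu_i(v)\le1$, and all the mass eventually stops. We obtain a measure on alternating walks from free rows to free columns. It has mass $1$ at each free vertex, and traverses each edge of $M$ from column to row with mass at most $1$. The description is symmetric in rows and columns.

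We claim that $\PP(\mu_\tau(v)>\theta/2)\le2^{-g}$ for some $\tau=\plog$. On the test graph, let $\hat\delta$ be the proportion of free rows. Put $u_0=\mu_0$, and obtain $u_{i+1}$ by transporting $(Pu_i-\bar u_i)_+$ along $M$, where $\bar u_i$ is the mean of $u_i$. By induction, $\bar u_i\le\hat\delta$, $\mu_i\le i\hat\delta+u_i$ and $\|u_i\|_2\le\lambda^i\sqrt n$. As $M$ is local, $\PP(\hat\delta\le2\delta)\to1$ when the test graph grows. Hence
\begin{equation}\label{eq:l2}
\PP(\mu_i(v)>\theta/4)\le64\lambda^{2i}/\theta^2\qquad\text{for }i=\plog.
\end{equation}

Root the ball around $v$ at $v$, and let $s,i\ge1$. Every row $v'\ne v$ that the reverse walk visits is free or matched to a child. Let $I(v')$ indicate that $v'$ is matched to a child and $\mu_i(v')>\theta/4$. This depends only on $M$ in the subtree below $v'$. The $s$-step transition probabilities are at most $\lambda^s$, so
\[\mu_{s+i}(v)\le\theta/4+\lambda^s\Big(1+\sum_{v'}I(v')\Big),\]
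where $v'$ runs over the other rows at depth at most $2s$. These indicators fall into at most $N=2sd^{r+2}$ classes, each consisting of at most $d^{2s}$ mutually independent variables. Choose $s=\plog$ with $\theta\lambda^{-s}/4>1+gN$. Then choose $i=\plog$ so that the bound in \eqref{eq:l2} is at most $d^{-2s}/4$. If $\mu_{s+i}(v)>\theta/2$, then some class contains $g$ ones. This has probability at most $N4^{-g}\le2^{-g}$, so we can take $\tau=s+i$.

\step3{The weighting.}
The \emph{initial segment} of an alternating walk ends at the first time $i$ at which $i=\tau$, or the current row has $\mu_i\le\theta/(2\tau)$. It is the whole walk if there is no such time. Define the \emph{final segment} symmetrically. Obtain $h$ from $M$ by augmenting along the union of the two segments of every walk, by the mass of that walk.

By Step 2, $h\ge0$ and $q\ge0$. The rule is local, because the continuations of any segment have total conditional mass $1$. A row is deficient only if initial segments end there, so $q(v)\le\theta/2+\mu_\tau(v)$ for rows, and similarly for columns. Every exceptional vertex is within distance $2$ of a row with $\mu_i>\theta/(2\tau)$ for some $i<\tau$, or of a corresponding column. Since $\EE\mu_i\le\delta$, this has probability $O(\tau^2\delta/\theta)\le\theta$.
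\end{proof}

An edge function $\varphi$ will be regarded as a flow from rows to columns. Its divergence $\dv\varphi$ equals $\varphi(v)$ at a row and $-\varphi(v)$ at a column. The next lemma says that small local errors do not accumulate over large sets.

\begin{lem}\label{lem:flux}
Let $g^{-O(1)}\le\varepsilon\le1$, and let $\varphi$ be a local edge function with $|\varphi|\le e^{\plog}$ and $|\EE\varphi_e|\le\varepsilon$. There is a negligible family such that, if it is avoided and $|\dv\varphi|\le\varepsilon$ everywhere, then
\[|\dv\varphi(X)|\le\varepsilon\cdot\plog\cdot|\partial X|\qquad\text{for all }X\subseteq V.\]
\end{lem}

\begin{proof}
Let $Q=e^{\plog}$ bound $|\varphi|$, and also the number of vertices and edges within range of any vertex or edge. Put $J=\lceil gQ^4/\varepsilon^2\rceil^4$, and choose $t=O(\log J)=\plog$ with $\lambda^t\le J^{-3}$. By Hoeffding's inequality and the local lemma, we can fix a partition of $V$ into $J$ classes such that $P^t(v,N)\in[1/(2J),2/J]$ for every vertex $v$ and class $N$.

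Consider a class $N$. For $y\in N$ put $\pi(v,y)=P^t(v,y)/P^t(v,N)$, and for $S\subseteq N$ put $F_S(v)=\pi(v,S)$. Define a multigraph $\Gamma_N$ on $N$ by adding, for each $uv\in U$, an edge $yy'$ of weight $\pi(u,y)\pi(v,y')$ whenever this is positive. The weights are at least $d^{-2t}$. The cut of $S$ has weight $\En(F_S)$, which by \eqref{eq:energy} is at least $\sqrt J\,|S|^{1/2}$ when $|S|\le|N|/2$.

For every bond $\partial S$ of every $\Gamma_N$, consider the event that
\begin{equation}\label{eq:flux}
\Big|\sum_v\dv\varphi(v)F_S(v)\Big|\le2\varepsilon\En(F_S)
\end{equation}
fails. The sum equals $\sum_{uv}\varphi_{uv}(F_S(u)-F_S(v))$, with $u$ a row. Thus its mean is at most $\varepsilon\En(F_S)$ in absolute value, and it depends on at most $Qd^{2t}\En(F_S)$ labels. Each label affects it by at most $2Q^2$, and these effects sum to at most $2Q^2\En(F_S)$. By the bounded differences inequality, the event has probability at most $2\exp(-\varepsilon^2\En(F_S)/(2Q^4))$. If it depends on a given label, then the bond contains one of $e^{\plog}$ specified edges. Since $\varepsilon^2\sqrt J/Q^4\ge g^2$, Lemma \ref{lem:bonds} shows that the family is negligible. When it is avoided, decomposition into bonds gives \eqref{eq:flux} for all $N$ and all $S\subseteq N$.

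Given $X$, put $f=P^t1_X$. Then $\sum_y\min\{f(y),1-f(y)\}\le\|f-1_X\|_1\le t|\partial X|$. Choose a class $N$ that carries at most a $1/J$ share of this sum, and let $S=N\cap X_f$. Then
\[\|F_S-1_X\|_1\le2J\sum_{y\in N}\sum_vP^t(y,v)|1_S(y)-1_X(v)|\le2t|\partial X|,\]
and so $\En(F_S)\le(1+2dt)|\partial X|$. The lemma follows from \eqref{eq:flux} and the bound on $|\dv\varphi|$.
\end{proof}

\subsection{Hubs and links}

Put
\[T=\lceil g^{2a+4}\rceil,\qquad\rho=T^{-20},\qquad\theta=\rho^{220},\qquad\sigma=T^{-9}.\]
Let $\ell$ be minimal with $\lambda^\ell\le\rho^{20}$, so that $d^\ell\le d\rho^{-50}$, and let $\ell'=4\ell+2$. Take $h$ from Lemma \ref{lem:local}, and obtain $h'$ by replacing the weights below $\rho^{10}$ with $0$. Let $L$ be the substochastic matrix on the rows that steps to a column according to $P$, and then to a row according to $h'$.

Independently of $h$, make each row a \emph{hub} with probability $\rho$, and let $Y$ be the set of hubs. A \emph{link} is a walk of $2\ell+1$ steps of $L$, hence of $\ell'$ edges, from one hub to another. Its weight is $1/\rho$ times the product of its transition probabilities, and we keep only links of positive weight. The \emph{load} of an edge is the total weight of the links that contain it. Its expectation is at most $\ell'\rho$.

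Let $H\subseteq U$ consist of the support of $h$, the edges within distance $\ell'$ of an exceptional vertex, and the edges of load greater than $T^{-10}$. This is a local subgraph, and Markov's inequality gives
\begin{equation}\label{eq:H}
\PP(e\in H)\le(1+\sigma)/d,\qquad\PP(\deg_H(v)\ge2)\le\sigma.
\end{equation}

Regard the links as arcs on $Y$. For $S\subseteq Y$, let $\beta(S)$ be the weight of the links that have exactly one end in $S$.

\begin{lem}\label{lem:hall}
If four negligible families are avoided, then the following hold.
\begin{enumerate}[(a)]
\item $\beta(S)=\Omega(\rho^{1/4}|S|^{3/4})$ for all $S\subseteq Y$ with $|S|\le|Y|/2$.
\item For all $S\subseteq Y$, the links leaving $S$ have weight at least $\beta(S)/3$.
\item If a set of links has at least $\beta(S)$ members leaving $S$ for every $S\subseteq Y$, then the union of $H$ and these links contains a perfect matching.
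\end{enumerate}
\end{lem}

\begin{proof}
The first family ensures that $q\le\theta$ everywhere. Then the row and column sums of $L^i$ are at least $1-\rho^9$ for $i\le2\ell+1$. The entries of $L^\ell$ are at most $\rho^{20}$. By Hoeffding's inequality conditional on $h$, a second family ensures that
\[L^\ell(Y,v)=\rho\pm\rho^6\quad\text{and}\quad L^\ell(v,Y)=\rho\pm\rho^6\qquad\text{for every row }v.\]
Let $\varphi$ be the sum of the links, viewed as flows with their weights. Its divergence vanishes outside $Y$, and the last display bounds it by $4\rho^5$ in absolute value. At a given row this bound fails with probability $e^{-\Omega(g)}$. Since all edges have the same law, $|\EE\varphi_e|\le5\rho^5$. The other two families come from Lemma \ref{lem:flux}, applied to $\varphi$ with $\varepsilon=5\rho^5$ and to $\psi=1/d-h$ with $\varepsilon=\theta$. Note that $\dv\psi$ equals $q$ on rows and $-q$ on columns.

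Given $S\subseteq Y$, write $\beta=\beta(S)$. For a row $u$ and a column $v$ put
\[F(u)=\frac{L^\ell(S,u)}{L^\ell(Y,u)},\qquad F(v)=\frac{(h'L^\ell)(v,S)}{(h'L^\ell)(v,Y)},\]
and let $X=X_F$. Classifying links by the edge that follows their first $\ell$ steps, we get
\begin{equation}\label{eq:beta}
\beta\ge\rho\,\En(F)/(2d).
\end{equation}
Also $\|F\|_1\ge|S|/(2\rho)$ and $\|1-F\|_1\ge|Y\setminus S|/(2\rho)$. So (a) follows from \eqref{eq:energy}.

By \eqref{eq:round} and \eqref{eq:beta}, $L^\ell(S,V\setminus X)\le2\rho\|F-1_X\|_1=O(\beta)$. A walk that enters $X$ uses an edge of $\partial X$, so $L^\ell(V\setminus X,X)\le2\ell|\partial X|$. Hence $|S\setminus X|=O(\ell\beta/\rho)$, and the same bound holds for $|(Y\cap X)\setminus S|$. The weight leaving $S$ minus the weight entering $S$ is $\dv\varphi(S)$, and
\[|\dv\varphi(S)|\le|\dv\varphi(X)|+O(\rho^4\ell\beta)\le\rho^4\cdot\plog\cdot\beta.\]
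This proves (b).

For (c), let $A$ be a set of rows and $B$ its neighborhood in the union. Let $b$ be the $h$-weight between $B$ and the rows outside $A$. Then
\[|A|-|B|=\dv\psi(A\cup B)-b.\]
Call an edge \emph{blocking} if it joins $B$ to a row outside $A$ and has positive $h'$-weight. There are at most $\rho^{-10}b$ such edges. Every $L$-walk in the union that leaves $A$ uses one. Each edge lies in at most $\rho^{-201}$ links, and is within distance $\ell'$ of at most $\rho^{-201}$ vertices. So $S=Y\cap A$ satisfies $\beta\le\rho^{-211}b$, and the corresponding set $X$ has $|\partial X|=O(\rho^{-212}b)$.

Consider a vertex with $q>0$ that is not within distance $\ell'$ of a blocking edge. All the edges near it belong to $H$. If it is a row in $A$, then its neighbors have $F=1$. If it is a column outside $B$, then its neighbors have $F=0$. So if it is a row in $A\setminus X$ or a column in $X\setminus B$, then it meets $\partial X$. Consequently
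\[\dv\psi(A\cup B)\le\dv\psi(X)+\theta\big(2|\partial X|+\rho^{-211}b\big)\le\theta\rho^{-212}\cdot\plog\cdot b\le b.\]
This is Hall's condition.
\end{proof}

\subsection{Excluding rootless cycles}

Write $w(v)$ for the partner of $v$ in $w$. A \emph{track} with $n$ steps is a sequence $v_0,\dots,v_n$ such that $v_iw(v_{i+1})\in U$ for all $i<n$. These are its \emph{edges}. It is \emph{rootless} if they avoid $Z$.

Let $K$ be the matrix that gives weight $1/d$ to each rootless step. By \eqref{eq:iso} and Cheeger's inequality for the walk killed at $Z$, we have $\|K\|\le1-1/(2d^2g^{2a+2})$. So $\|K^T\|\le e^{-g}$, and $K^T(X,X)\le e^{-g}|X|$ for every $X$. We can therefore order $V$ greedily so that
\[\sum_{u\succeq v}\big(K^T(u,v)+K^T(v,u)\big)\le2e^{-g}\qquad\text{for every }v.\]
A \emph{valley} is a rootless track with $2T$ steps such that $v_T\preceq v_0$ and $v_T\preceq v_{2T}$. At most $2e^{-g}d^{2T}$ valleys have a given vertex in a given position. If $M\cup w$ has a cycle that avoids $Z$, then $M$ contains a valley: go around the cycle repeatedly, and let $v_T$ be the least vertex of the resulting sequence. So it suffices to find a perfect matching that contains no valley.

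A collection of tracks with a common start forms an abstract rooted tree, whose nodes are their initial segments. Each node is mapped to its last vertex. Fix $R=\plog$ exceeding ten times the range of $H$ and ten times $\ell'$. Two nodes \emph{collide} if they are more than $R$ steps apart in the tree, but their images are within distance $R$ in $U\cup w$. If two distinct nodes do not collide, then their images are at distance more than $R$ in $U$. Indeed, the path between them contains a wire, and would otherwise create a cycle of length at most $3R$. Thus the edges of $H$ at pairwise non-colliding nodes are independent.

Say that a collection of tracks is \emph{almost present} if all but at most one of the steps in its tree use edges of $H$.

\begin{lem}\label{lem:tracks}
If three negligible families are avoided, then the following hold.
\begin{enumerate}[(a)]
\item No almost present collection of tracks with at most $2T$ steps each has a collision.
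\item No valley is almost present.
\item Every vertex is the start of at most $T^2$ tracks in $H$ with at most $2T$ steps.
\end{enumerate}
\end{lem}

\begin{proof}
Each event below concerns one tree with $g^{O(1)}$ nodes, and depends on the labels near their images. So it suffices to show that the events with a given vertex among these images have total probability $e^{-\Omega(g)}$.

(a) A minimal tree with a collision is a path with $n\le4T$ steps in which only the two ends collide. The nodes at which its steps start are pairwise non-colliding, and only the root can start two steps. By \eqref{eq:H}, the tree is almost present with probability $O(Td^{-n})$. The girth gives $n\ge g/3$. Fix the shape and the image of one node. One of the ends is at least $g/6$ steps away from that node. Choose the last $g/6$ steps toward this end after all the others. By the girth, different choices give different images of the end, so at most $(d+1)^{R+1}$ choices produce a collision. The total probability is thus at most $e^{\plog}d^{-g/6}$.

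(b) By (a), we need only exclude valleys without collisions. Each is almost present with probability $O(Td^{-2T})$. The total is $O(T^2e^{-g})$.

(c) Suppose that the tree of these tracks has $g$ nodes whose images have degree at least $2$ in $H$. Mark $g$ such nodes, including all such ancestors of each marked node, and consider the union of the tracks to them. By (a), we need only exclude trees without collisions. There are at most $(3gT)^g$ shapes. If there are $n\le2gT$ unmarked nodes, then each has one child, and there are at most $d^{n+g}$ embeddings with one image prescribed. By \eqref{eq:H}, each occurs with probability at most $2\sigma^gd^{-n}$. The total is at most $g^{O(1)}(3dgT\sigma)^g\le e^{-g}$. Once these events are avoided, every such tree has at most $dg$ leaves, and hence at most $T^2$ nodes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:root}]
Fix labels for which the conclusions of Lemmas \ref{lem:hall} and \ref{lem:tracks} hold. Call two edges outside $H$ \emph{related} if they are the first and last edges of a track with between $2$ and $2T$ steps whose other edges lie in $H$.

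No two edges of the same link are related, even if they are equal. Otherwise the middle part of the track would either have a collision, contrary to Lemma \ref{lem:tracks}(a), or create a cycle of length $\plog$ in $U\cup w$. By Lemma \ref{lem:tracks}(c), every edge is related to at most $2dT^2$ edges, and each of these has load at most $T^{-10}$.

Apply Lemma \ref{lem:sample} to the links, with their weights multiplied by $T^6$. Forbid the pairs of links that contain related edges. The weights lie between $e^{-\plog}$ and $1$. By Lemma \ref{lem:hall}(a) we may take $\kappa=\Theta(T)$. The forbidden partners of any link have total weight $O(\ell'T^{-2})$. So the lemma applies. By Lemma \ref{lem:hall}(b), at least $T^6\beta(S)/4$ selected links leave each $S\subseteq Y$. By Lemma \ref{lem:hall}(c), the union of $H$ and the selected links contains a perfect matching $M$.

No two edges of $M$ are related, so any valley in $M$ is almost present. By Lemma \ref{lem:tracks}(b), there is none.
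\end{proof}

\section{Regular subgraphs and switches}\label{sec:blocks}

\subsection{Expanding fractional matchings}

We need a subgraph that is both expanding and exactly regular. Passing to an expander usually destroys regularity, so we obtain both properties from a single extremal choice.

\begin{lem}\label{lem:block}
There is an absolute constant $c>0$ such that the following holds for $1\ll k\ll m_0$. Every bipartite graph with maximum degree at most $2k$, average degree at least $k/50$ and girth greater than $m_0$ has a nonempty subgraph with a fractional perfect matching $x$ such that $c/k\le x_e\le1/(ck)$ for all its edges, and $x(\partial X)\ge c\langle X\rangle^{3/4}$ for all its vertex sets.
\end{lem}

\begin{proof}
Put $\psi(0)=0$ and $\psi(y)=y\log(ky)+1/k\ge y$ for $y>0$. Put $f(s)=s+(1+s)^{3/4}-1$, so that $1\le f'\le2$. For nonnegative weights $x$ with $z_v:=x(v)\le1$ for all $v$, let $|x|$ be the total weight and let
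\[\Phi(x)=\sum_e\psi(x_e)+30\sum_vz_v\log(1/z_v).\]
Choose $x\ne0$ minimizing $\mu=\Phi(x)/f(|x|)$. The minimum exists, as the ratio is lower semicontinuous and tends to infinity at $0$. We have $\mu\ge1/2$, and comparison with the constant weight $1/(2k)$ gives $\mu=O(1)$. The function $\Psi=\Phi-\mu f(|\cdot|)$ is nonnegative and vanishes at $x$. We pass to the support of $x$. Note that deleting edges of total weight $y$ increases the second term of $\Phi$ by at most $60y$.

\step1{The weights.}
Slightly decreasing $x_{uv}$ cannot decrease $\Psi$. This gives $kx_{uv}=O((z_uz_v)^{30})$. Summing over $v$ gives $z_u=O(z_u^{30})$, so $z_u=\Omega(1)$. Deleting $e$ cannot decrease $\Psi$ either. So $\psi(x_e)=O(x_e)$, which gives $x_e=\Omega(1/k)$.

\step2{Expansion.}
Let $\beta=x(\partial X)$, and let $s\le s'$ be the weights inside the two sides of the cut. Applying $\Psi\ge0$ to each side, we get
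\[O(\beta)\ge f(s)+f(s')-f(s+s')\ge(1+s)^{3/4}/4-1.\]
If $|X|\le m_0$, then $X$ spans a forest, and Step 1 gives $\beta\ge z(X)/2$. The two bounds together give $\beta=\Omega(\langle X\rangle^{3/4})$.

\step3{Resistance.}
Regard the weights as conductances, and send a unit current from $u$ to $v$. We bound the resistance by the usual level set argument (compare \cite{BK}). If a level set of the potential has boundary weight $\beta$, then edges with potential drop at most $2/\beta$ carry at least half of this weight. So lowering the level by $2/\beta$ increases the volume $z(X)$ of the level set by at least $\beta/2$.

Start at $u$. While the level set has at most $m_0$ vertices, its volume grows by a factor of $5/4$ in each step, and the total drop is at most $20/z_u$. By Step 2, the further drop needed to exceed half of the total volume is $O(m_0^{-1/2})$. The same holds from $v$. So the resistance is at most $21(1/z_u+1/z_v)$.

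\step4{Regularity.}
Suppose that $z_u,z_v<1$ for two distinct vertices. Let $i$ be the unit current from $u$ to $v$, with all edges oriented from the first side to the second. The weights $x+yi$ are feasible for small $|y|$. They change $z_u$ and $z_v$ by $\pm y$, fix all other vertex sums, and change $|x|$ by $0$ or $\pm y$. The second derivative of $\Psi(x+yi)$ at $0$ is at most
\[\sum_ei_e^2/x_e-30(1/z_u+1/z_v)+\mu\big|f''(|x|)\big|.\]
The first term is the resistance. The last is small, because Step 1 and the girth force $|x|=\Omega(m_0)$. So the second derivative is negative, a contradiction. Hence at most one vertex has $z_v<1$. The two sides have equal sums, so there is no such vertex.
\end{proof}

\subsection{Switches}

\begin{defn}
A \emph{switch} is a connected graph with four distinguished vertices, called \emph{legs}, and two spanning subgraphs, called \emph{states}. Each state consists of two disjoint paths whose ends are the four legs, and the two states pair the legs differently. An \emph{$r$-chain} consists of $r$ disjoint switches and $r-1$ further disjoint paths, where the $i$-th path joins a leg of the $i$-th switch to a leg of the next and otherwise avoids the switches. The remaining $2r+2$ legs are the legs of the chain.
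\end{defn}

If the two paths of a state lie on different cycles of a $2$-factor, then changing the state merges these cycles.

Every even cycle can be completed to a switch by joining certain disjoint pairs of its vertices with disjoint paths (compare \cite{HMMP}). The states consist of these paths and one of the two perfect matchings of the cycle. Indeed, a $4$-cycle is already a switch. In a longer cycle $v_1v_2v_3\cdots$, joining $v_2$ to $v_4$ reduces the problem to the cycle $v_1v_3v_5v_6\cdots$.

The next proof uses the limited contact of shortest paths with a growing ball, an idea from \cite{LM}. It was applied to shortest cycles in \cite{GKKL}.

\begin{lem}\label{lem:chain}
Let $k\ll m_0$. Every graph on at most $m$ vertices with maximum degree at most $2k$, average degree at least $40$ and girth greater than $m_0$ contains a $21$-chain on at most $(\log m)^{12}$ vertices.
\end{lem}

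\begin{proof}
By the theorem of Koml\'os and Szemer\'edi \cite{KS}, there is a bipartite subgraph $Q$ of average degree at least $10$ in which $|N(X)|\ge\varepsilon|X|/\log^2(15|X|)$ for $1\le|X|\le|Q|/2$. Here $\varepsilon>0$ is absolute. We may assume $|Q|=m$, and $m>m_0$ by the girth. Put $R=\sqrt{\log m}$.

Choose cycles $C_1,\dots,C_{21}$ as follows. Delete the $o(m)$ vertices within distance $R$ of the earlier cycles, pass to a subgraph of minimum degree at least $3$, and let $C_i$ be a shortest cycle in it. Its length $\ell_i$ lies between $m_0$ and $4\log m$. In this subgraph, grow from each vertex of $C_i$ a tree of depth $\lceil4\log_2\ell_i\rceil$ that avoids the edges of $C_i$. The trees are disjoint, since $C_i$ is shortest, and each has at least $\ell_i^3$ vertices. Also choose $\sum_i\ell_i$ connected sets of size $(\log m)^{10}$, called \emph{anchors}, at distance at least $R$ from each other and from the cycles.

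We join the cycle vertices to distinct anchors. At each step, pick an unused anchor and take a shortest path to it from the union of the unused trees, avoiding the other anchors and all earlier paths. Extend the path inside its tree to the cycle, and discard the rest of this tree. We claim that the extended path has length at most $(\log m)^4$.

To see this, grow a ball from an unused tree of $C_i$, avoiding the earlier paths. At radius $r\le R/4$, the ball is adjacent to no anchor and to no path from another cycle. An earlier path from $C_i$ was chosen shortest while this tree was available. So the ball can be adjacent only to the extension of that path and to its first $r+2$ vertices. This accounts for at most $2(\ell_i+r)^2$ vertices. By induction, the ball has at least $(\ell_i+r)^3$ vertices and loses at most half of its guaranteed expansion. At radius $R/4$ it has at least $\exp((\log m)^{1/7})$ vertices. The same holds for a ball grown from the anchor, because all the paths together have at most $(\log m)^6$ vertices. From then on all obstacles are negligible, and both balls exceed $m/2$ within $O(\log^3m)$ steps. This proves the claim.

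The same growth argument lets us join the anchors in any prescribed pairs by disjoint paths of length at most $(\log m)^4$. So any disjoint pairs of cycle vertices can be joined by disjoint paths, on at most $(\log m)^{12}$ vertices in all. Choose the pairs that form a chain.
\end{proof}

\begin{lem}\label{lem:rootedchain}
Let $k\ll m_0$. Let $Q$ have at most $m$ vertices, degrees between $100$ and $2k$, and girth greater than $m_0$. Let $A,F$ be disjoint vertex sets with $|A|>10k|F|$. Then $Q-F$ contains a $10$-chain and a path from $A$ to one of its legs, otherwise disjoint from it, on at most $2(\log m)^{12}$ vertices in all.
\end{lem}

\begin{proof}
Some ball around $A$ in $Q-F$, of radius $O(k\log m)$, grows by a factor of at most $1+1/(10k)$ in the next step. This ball has average degree at least $99$, so it contains a $21$-chain as in Lemma \ref{lem:chain}. Take a shortest path in $Q-F$ from $A$ to the chain. Its end lies outside the $10$-chain formed by the first ten switches, or outside the one formed by the last ten. Continue through the rest of the $21$-chain to a leg of that $10$-chain.
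\end{proof}

\section{Tough graphs}\label{sec:tough}

\subsection{Two disjoint reserves}

\begin{prop}\label{prop:reserve}
Let $1\ll k\ll K\ll\tau\ll t$, and let $G$ be a $t$-tough graph on $V$ that is not complete. Then there are disjoint sets $W,Z,Y\subseteq V$, a subgraph $A$ vertex-disjoint from them, and a spanning subgraph $H$, such that the following hold.
\begin{enumerate}[(i)]
\item $c(G[W]-S)\le1+|S|/\tau$ for all $S\subseteq W$.
\item In $H$, every vertex has between $0.97K$ and $K$ neighbors in $W$, and at most $0.03K$ outside $W$. It has $(1\pm10^{-3})K/100$ neighbors in $Z$, and $(1\pm10^{-3})K/(200\sqrt k)$ in $Y$.
\item $A$ has maximum degree at most $3$. It is the union of connected graphs $A_1,\dots,A_{20}$, and every edge lies in at most two of them.
\item Every $v\in Z$ has distinct neighbors $\pi_j(v)\in V(A_j)$, $j\le20$, of degree at most $2$ in $A$. The maps $\pi_j$ have disjoint images, and their fibers have size bounded by an absolute constant.
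\end{enumerate}
\end{prop}

We first describe a construction that will be used twice. Let $q\ll\Lambda\ll K'\ll t$. Suppose that $G$ has a spanning subgraph of maximum degree at most $2K'$ in which every vertex has $(1\pm\Lambda^{-2})\alpha K'$ neighbors in a set $V_0$, where $\alpha\ge1/100$.

\emph{Cells.} Give each vertex of $V_0$ a uniformly random color in $[q]$, and a random layer $l\in[2\Lambda]$ with probability proportional to $(1+1/\Lambda)^l$. By splitting and Hall's theorem, in each color every layer but the last can be matched into the next. The resulting paths that start in the first $\Lambda$ layers are the \emph{cells}. They have more than $\Lambda$ vertices each. Let $P_i$ be the vertex set of the cells of color $i$. Every vertex has at least $\alpha K'/(5q)$ neighbors in the first $\Lambda$ layers of color $i$. By Hall's theorem there is a map $p_i:V\to P_i$ that fixes $P_i$, sends every other vertex to a neighbor, and has fibers of size at most $2000q$.

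\emph{Connectors.} Fix a color $i$. If $v$ lies on a cell of another color, let $v'$ be a neighbor of $v$ on that cell. Otherwise let $v'=v$. Assign $v$ to the cell containing $p_i(v')$. If the ends of an edge $uv\in G$ are assigned to different cells, choose a path between $p_i(u')$ and $p_i(v')$ inside the walk
\[p_i(u'),\ u',\ u,\ v,\ v',\ p_i(v').\]
This is a \emph{connector} of color $i$. Because of the steps to $u'$ and $v'$, adding disjoint connectors to the cells keeps the maximum degree at most $3$.

Let $\mathcal M$ be the direct sum, over the colors, of the graphic matroids with cells as vertices and connectors as edges. Given an auxiliary graph $J$ on $V$ of maximum degree $\Delta\ll\Lambda$, say that two vertex sets \emph{conflict} if they are within distance $10^4$ in $J$.

\begin{claim}\label{cl:connect}
If the cells of one color are partitioned into $r\ge2$ parts, then at least $\sqrt\Lambda\,r$ pairwise non-conflicting connectors join different parts.
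\end{claim}

\begin{proof}
The assignment extends the partition to $V$, and every part has at least $\Lambda$ vertices. Take a maximal matching of edges between different parts. If it had fewer than $\Lambda r/4$ edges, then deleting its vertices would leave more than $r/2$ components, contradicting toughness. Each vertex lies in $O(q)$ of the connectors given by this matching. So each of them conflicts with $O_{q,\Delta}(1)$ others, and we can choose greedily.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reserve}]
Take constants
\[\tau\ll q\ll C\ll K_2\ll\Lambda_2\ll K_1\ll\Lambda_1\ll K_0\ll t,\]
with $K_0$ even. By the theorem of Enomoto, Jackson, Katerinis and Saito \cite{EJKS}, $G$ has a $K_0$-regular spanning subgraph. Split $V$ with respect to it into sets $V_0,Z_0,Y_0,W_0$, with probabilities $1/100$, $1/100$, $1/(200\sqrt k)$ and the remainder. Thin the edges inside each class and between each two classes. This gives nested subgraphs $H_1\supseteq H_2\supseteq H$, of degrees about $K_1$, $K_2$ and $K$, with the same proportions.

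\step1{The connecting reserve.}
Construct cells in $V_0$ with $100$ colors and $\Lambda=\Lambda_1$. Divide the colors into $20$ groups, and number the colors in each group from $1$ to $5$. For each ordered pair $i\ne i'$ in a group, consider the vertices of $P_i$ in layers congruent to $i'$ modulo $100$. Match them into the vertices of $P_{i'}$ in layers $l\le\Lambda_1$ with residues $10i,\dots,10i+9$. This is possible by Hall's theorem. Call the matching edges \emph{rungs}. They are pairwise disjoint.

For each $v\in V$ and each group $j$, choose a set $N_j(v)$ of $3^{1000}$ neighbors of $v$ in cells of this group, in layers with residues $60,\dots,99$. By Hall's theorem we can do so with every vertex in $O(1)$ of these sets.

Let $J$ consist of $H_1$, the cells, the rungs and the edges from each $v$ to the sets $N_j(v)$. A flat of $\mathcal M$ of corank $r\ge1$ divides the cells of some color into at least $\max\{2,r/100\}$ parts. So Claim \ref{cl:connect} and Lemma \ref{lem:base} give a base of pairwise non-conflicting connectors. Let $T_i$ be the connected graph formed by the cells and the chosen connectors of color $i$. Every vertex lies in at most two of the $T_i$. Delete the rungs that meet a chosen connector. Let $B_j$ be the union of the five graphs $T_i$ and the remaining rungs of group $j$. The graph $B=\bigcup_jB_j$ has maximum degree at most $3$, and each of its edges lies in at most two of the $B_j$.

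Any $700$ consecutive vertices of a cell still have a rung to every other color of the group. In particular $B_j$ is connected, and it has the following property.
\begin{quote}
$(*)$ If a set $S$ avoids $T_i$ for some color $i$ of group $j$, then every vertex of $B_j$ at distance more than $710$ from $S$ in $B_j$ is in the component of $B_j-S$ that contains $T_i$.
\end{quote}
We call this the \emph{main component}.

\step2{The covering reserve.}
Put $W_1=W_0\setminus V(B)$. Every $H_1$-neighborhood contains at most six vertices of the chosen connectors. So we can construct new cells and connectors in $W_1$, using $H_1$, with $q$ colors and $\Lambda=\Lambda_2$. From now on $P_i$, $p_i$ and $\mathcal M$ refer to these.

Let $W_2\subseteq W_1$ be a maximal set in which every independent set $I$ has at least $C|I|$ neighbors, and put $L=W_1\setminus W_2$. By maximality, every nonempty $L'\subseteq L$ contains an independent set $I$ with fewer than $C|I|$ neighbors in $L'$. Removing $I\cup N(I)$ and repeating, we find an independent set of size at least $|L'|/(C+1)$ in $L'$. By toughness, at least $t|L'|/(C+1)$ vertices of $G$ have a neighbor in $L'$.

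Add to $\mathcal M$, as a direct summand, a partition matroid with $C$ classes for each $v\in L$. Each of these classes is a copy of $N(v)$. The \emph{support} of an element is the corresponding neighbor, or the vertex set of the connector. Define conflicts between supports using the graph $J'$ that consists of $H_2$, $B$ and the edges from each $v$ to the sets $N_j(v)$.

We now add a constraint that protects $B$. The support of an element $e$ has at most two vertices in $B$, so it avoids some $T_i$ in each group. Let $X_{e,j}$ be the set of vertices of $B_j$ outside the main component after this support is deleted. By $(*)$, $|X_{e,j}|\le3^{720}$. Choose a forest in $B_j$ that gives each vertex of $X_{e,j}$ one parent edge, so that following parents leads out of $X_{e,j}$. Let $F_{e,j}$ consist of the other edges of $B_j$ that meet $X_{e,j}$. Let $F_e$ be the disjoint union of the $F_{e,j}$, in the direct sum of the cographic matroids of the $B_j$.

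A conflict-free family is then admissible exactly when each graph $B_j-\bigcup_eX_{e,j}$ is connected. This holds if, in each group, all the supports avoid the same $T_i$. Indeed, by $(*)$, any component cut off by the union of the supports is close to only one of them. So every conflict-free family has an admissible subfamily containing a $5^{-20}$ share of its members.

Consider a flat of corank $r\ge1$. If at least half of the corank comes from $\mathcal M$, then Claim \ref{cl:connect} gives a conflict-free family of size $\sqrt{\Lambda_2}\,r/(2q)$ outside the flat. Otherwise at least $r/(2C)$ vertices of $L$ have a class outside the flat, and their neighbors give such a family of size $\Omega_{C,K_2}(tr)$. So Lemma \ref{lem:base} gives an admissible base.

Let $W$ be the union of $W_1$ and the supports of this base. Put $A_j=B_j-\bigcup_eX_{e,j}$, and obtain $Z$ and $Y$ from $Z_0$ and $Y_0$ by removing $V(B)\cup W$. Every $H_2$-neighborhood meets at most one connector from Step 1 and at most one support, which gives (ii). Property (iii) is clear. Each $N_j(v)$ meets at most one connector from Step 1 and at most one set $X_{e,j}$. Any of its other vertices can serve as $\pi_j(v)$, which gives (iv).

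\step3{The toughness of $W$.}
Every independent set $I\subseteq W$ has at least $C|I|/3$ neighbors in $W$. Indeed, a third of $I$ lies in one of $W_2$, $L$ and $W\setminus W_1$. In the first case we use the definition of $W_2$. In the second we use the chosen neighbors, which are all distinct. In the third, each vertex has at least $K_2/2$ neighbors in $W_1$ in the graph $H_2$, while no vertex has more than two $H_2$-neighbors in $W\setminus W_1$.

Let $S\subseteq W$, and call a component of $G[W]-S$ small if it has at most $q^2$ vertices. If there are $c_1$ small components, then picking a vertex from each gives $Cc_1/3\le|S|+q^2c_1$. If a component misses some $P_i$, then $p_i$ maps it into $S$. So such components have at most $2000q|S|$ vertices in total, and at most $2000|S|/q$ of them are not small. Let $c_2$ components meet every $P_i$. The new cells and chosen connectors of color $i$ form a connected graph $T_i'$ of maximum degree at most $3$, so $c_2\le1+2|S\cap V(T_i')|$. Averaging over $i$ gives $c_2\le1+4|S|/q$. The three bounds imply (i).
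\end{proof}

\subsection{Covering the remaining vertices}

We use a theorem of Katerinis \cite{Kat}. For every $b$, every sufficiently tough graph with sufficiently many vertices has a spanning subgraph with any prescribed degrees in $[1,b]$ that have even sum.

\begin{lem}\label{lem:cover}
In the setting of Proposition \ref{prop:reserve}, let $T$ and $L$ be disjoint subsets of $V\setminus W$, where $Y\subseteq T$ and $|T|$ is even. Then $W\cup L\cup T$ can be partitioned into paths with at least two edges whose set of ends is exactly $T$.
\end{lem}

\begin{proof}
Let $d$ be an even integer close to $0.9K$. Join each vertex of $L$ to $d$ of its $H$-neighbors in $W$. Each vertex of $W$ receives at most $d/20$ edges. By (i) and the theorem of Katerinis, we can add edges inside $W$ to obtain a $d$-regular graph $R$ on $W\cup L$. Split $W\cup L$, with respect to $R$ and $H$, into layers $l\in[k]$ with probabilities proportional to $(1+1/k)^l$.

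Define an auxiliary graph with a vertex $v^-$ for each $v\in W\cup L\cup T$, and a vertex $v^+$ for each $v\in W\cup L$. Its edges are:
\begin{itemize}
\item $u^-v^-$, for $uv\in G$ with $u\in W$ and $v\in W\cup L$;
\item $u^+v^-$, for $uv\in R$ with $v$ in the layer after that of $u$;
\item $u^+v^-$, for $uv\in H$ with $u\in W\cup L$ and $v\in T$.
\end{itemize}
A perfect matching projects to a multigraph with degree $1$ on $T$ and degree $2$ elsewhere. From any vertex of $W\cup L$, following the edges at the copies $u^+$ leads to $T$. So every component is a path as required, and it suffices to find a perfect matching.

Comparing degrees gives three estimates.
\begin{enumerate}[(a)]
\item A set $O$ of vertices $u^+$ has at least $(1+1/(2k))|O|$ neighbors, none of them from the first layer. For the last layer we use $Y\subseteq T$: each vertex has at least $K/(300\sqrt k)$ $H$-neighbors in $T$, and at most $3K/k$ in the last layer.
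\item A set $I_1$ of vertices $v^-$, with $v\in L$ in the first layer, has at least $2|I_1|$ neighbors $u^-$ from the first layer.
\item A set $I_2$ of other vertices $v^-$, with $v\in L\cup T$, has at least $|I_2|$ neighbors $u^+$.
\end{enumerate}

The auxiliary graph has even order. If it has no perfect matching, then the Gallai--Edmonds theorem gives a set $S=S^-\cup S^+$ whose deletion leaves at least $|S|+2$ components, all factor-critical. By (i), at most $1+|S^-|/\tau$ of them contain some $v^-$ with $v\in W$. The others are bipartite, and hence are single vertices. They form sets $O,I_1,I_2$ as above, whose neighbors lie in $S$. So the number of components is at most
\[1+\frac{|S^-|}\tau+\frac{|S^-|}{1+1/(2k)}+|S^+|\le1+|S|,\]
a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Take constants $1\ll k\ll m_0\ll K\ll\tau\ll t_0$, and put $k_0=\lceil\log^2k\rceil$ and $D=\lceil k^{1/10}\rceil$. Let $G$ be $t_0$-tough. We may assume that it is not complete, and apply Proposition \ref{prop:reserve}.

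Keep each edge of $H[Z\cup Y]$ with probability $K^{-1+1/(2m_0)}$. By Lemma \ref{lem:lll}, some outcome has no cycle of length at most $m_0$, and has all degrees into $Z$ and $Y$ close to their expectations. By thinning we obtain a graph $H'$ of girth greater than $m_0$, in which every vertex has $(1\pm0.01)k$ neighbors in $Z$ and at most $\sqrt k$ in $Y$. Steps 1 to 4 take place in $H'$, apart from the edges to $A$.

\step1{Scales.}
Put $m_j=m_0^{2^j}$ and $E_0=\emptyset$. Obtain $E_j\subseteq Z$ from $E_{j-1}$ in two steps. First add all vertices with at least $k_0$ neighbors in $E_{j-1}$. Then add the vertices of a maximal family of disjoint subgraphs of the remainder, each with minimum degree at least $k_0$ and at most $m_j$ vertices. Call these subgraphs \emph{pieces}, and say that the vertices of $E_j\setminus E_{j-1}$ have \emph{stage} $j$. Eventually $E_j=Z$. For every $j\ge0$, each subgraph of $H'[Z\setminus E_j]$ on at most $m_j$ vertices has a vertex of degree less than $k_0$.

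Color each vertex of $Z$ red with probability $1/100$, and blue otherwise. By the local lemma we may assume the following.
\begin{itemize}
\item Every vertex of $Z\cup Y$ has at least $0.95k$ blue neighbors.
\item Every vertex of a piece has at least $100$ red neighbors in its piece.
\item Every other vertex of $Z$ has a red neighbor of smaller stage.
\end{itemize}
For each $v\in Z$, let $f(v)$ be one such red neighbor. The \emph{route} of a blue vertex $v$ is the path $v,f(v),f(f(v)),\dots$, stopped at the first red vertex that lies in a piece. A route that starts in $E_j$ stays in $E_j$ and has at most $j$ edges. So every vertex lies on at most $(3k)^j$ such routes.

\step2{Blocks.}
Let $c$ be the constant from Lemma \ref{lem:block}. A \emph{block of level} $j\ge2$ is a $D$-regular bipartite graph $U$ on blue vertices of $E_j\setminus E_{j-2}$, with $|\partial_UX|\ge(c/2)D\langle X\rangle^{3/4}$ for all $X$, together with a perfect matching $M_U\subseteq H'\setminus U$ of $V(U)$. Take a maximal family of vertex-disjoint blocks, and call the other blue vertices \emph{spare}.

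The spare vertices span no subgraph of minimum degree at least $k/10$. Indeed, a vertex of stage $j$ has fewer than $k_0$ neighbors in $E_{j-2}$. So in such a subgraph, some two consecutive stages would induce average degree at least $k/25$. After passing to a bipartite subgraph, Lemmas \ref{lem:block} and \ref{lem:regular} would give another block. We can therefore order the spare vertices so that each has fewer than $k/10$ earlier spare neighbors.

\step3{Opening the blocks.}
Mark each edge of each $M_U$ with probability $1/(10D)$, and give it a random type, $1$ or $2$. \emph{Open} a marked edge if no edge of $U$ joins it to another marked edge. Its two ends are then \emph{open vertices} of its type. The open vertices are independent in $U$. By the local lemma we may assume that
\begin{itemize}
\item every vertex of a block $U$ is within distance $2$ in $U$ of an open vertex of type $2$;
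\item every vertex outside the blocks that has at least $k/3$ neighbors in blocks has at least $k^{0.8}$ open neighbors of type $1$.
\end{itemize}
Here the girth provides $D$ independent trials for the first condition and $k/3$ for the second, so each fails with probability $\exp(-k^{\Omega(1)})$.

Send one unit of flow from each vertex of $Y$. A vertex outside the blocks with at least $k/3$ neighbors in blocks divides its flow equally among its open neighbors of type $1$. Any other vertex outside the blocks divides it equally among its later spare neighbors, or among all its spare neighbors if it is in $Y$. There are at least $k/2$ of these. By induction along the order, each spare vertex carries at most
\[\frac2k\Big(\sqrt k+\frac k{10}\cdot\frac3{\sqrt k}\Big)\le\frac3{\sqrt k}.\]
So each open vertex receives at most $7\sqrt k/k^{0.8}<1$. By the integrality of flows, there are disjoint paths from all the vertices of $Y$, through spare vertices, to open vertices of type $1$. Call them \emph{access paths}.

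\step4{Roots and chains.}
Put $s_j=(\log m_j)^{13}$ and $\Lambda_j=k^{5j}s_j^2$. Then $\Lambda_j\le(\log m_{j-2})^{O_k(1)}$. A block of level $j$ has more than $m_{j-2}$ vertices. Partition it into connected \emph{clusters} with between $\Lambda_j$ and $(D+1)\Lambda_j$ vertices.

An \emph{option} for a cluster consists of:
\begin{itemize}
\item an open vertex of type $2$ within distance $2$ of the cluster in its block, called the \emph{root}, together with its route;
\item a $10$-chain in the red part of the piece where the route ends, and a path in that part continuing the route to a leg and otherwise avoiding the chain, on at most $2(\log m_i)^{12}$ vertices in all, where $i$ is the stage of the piece;
\item the edges $v_l\pi_l(v_l)$, where $v_1,\dots,v_{20}$ are the other legs of the chain.
\end{itemize}
We claim that the clusters can be given vertex-disjoint options. We apply Lemma \ref{lem:base} to the partition matroid with one class for each cluster, where two options conflict if they share a vertex.

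Let $I$ be a nonempty set of clusters. Choose $j$ such that the set $I_j$ of its clusters of level $j$ has $|I_j|\ge2^{-j}|I|$. Let $\Theta$ be a maximal family of disjoint options for clusters in $I_j$, allowing several for one cluster. Its members lie in $E_j\cup V(A)$. Every option, of any level, has at most $s_j$ vertices in this set. So it suffices to show that $|\Theta|>s_j|I|$.

Suppose not. Let $F$ consist of the vertices of the members of $\Theta$, and the vertices $v\in Z$ for which some $\pi_l(v)$ is such a vertex. Then $|F|\le2s_j|\Theta|\le2^{j+1}s_j^2|I_j|$. The clusters in $I_j$ have at least $\Lambda_j|I_j|/k$ possible roots. The routes from these roots that avoid $F$ have at least
\[\frac{\Lambda_j|I_j|}{k(3k)^j}-|F|>10k|F|\]
distinct ends. In some piece the number of these ends is more than $10k$ times the number of vertices of $F$. Lemma \ref{lem:rootedchain}, applied to the red part of this piece, contradicts the maximality of $\Theta$. This proves the claim.

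Fix such options. Every block $U$ of level $j$, with its chosen roots, satisfies the hypotheses of Theorem \ref{thm:root} with $m=m_{j-2}$ and $a=O_k(1)$. Only (iii) needs checking. Suppose that $X$ contains no root. Every cluster meeting $X$ is within distance $2$ of a root, and hence within distance $2$ of an edge of $\partial_UX$. So $|X|\le k\Lambda_j|\partial_UX|$.

\step5{Joining the chains.}
West and Wu \cite{WW} proved that if a set $S$ of vertices cannot be separated by deleting fewer than ten edges, then there are edge-disjoint paths with ends in $S$ whose pairs of ends form a connected graph on $S$. By splitting paths, we may assume that their interiors avoid $S$.

Add to $A$ one vertex for each chosen chain, incident with the twenty edges from its legs to $A$. An edge cut that separates two of these vertices must meet each of the twenty graphs $A_l$ or the edges attached to it. By Proposition \ref{prop:reserve}(iii), it has at least ten edges. All other vertices have degree at most $3$, so the paths given by the theorem are internally vertex-disjoint. In $G$ they are disjoint \emph{joining paths} between legs, and they connect all the chains.

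\step6{The Hamilton cycle.}
Consider the union of the following subgraphs: a perfect matching of each block $U$, the unopened edges of the matchings $M_U$, the access paths, the paths from the roots to the chains, the chains with each switch in one of its states, and the joining paths. This graph has maximum degree $2$ and avoids $W$. Its set $T$ of vertices of degree $1$ has even size and contains $Y$. Apply Lemma \ref{lem:cover}, with $L$ the set of unused vertices outside $W$. We obtain a $2$-factor of $G$ in which every cycle meets a block or a chain.

Now process the blocks one at a time. Deleting the current perfect matching of $U$ leaves paths that pair up the vertices of $U$. Let $w$ be this pairing. Each pair is either an unopened edge of $M_U$ or a pair of open vertices. So $w$ has no edge in $U$. By Theorem \ref{thm:root}, we can insert a new perfect matching of $U$ such that every cycle through $U$ contains a root, and hence meets a chain. Cycles that avoid $U$ are unchanged. When all blocks have been processed, every cycle meets a chain.

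Finally, as long as the two paths of some switch lie on different cycles, change its state. This decreases the number of cycles. At the end each switch lies on one cycle, and so does each chain. Because of the joining paths, all the chains lie on the same cycle. Since every cycle meets a chain, this is a Hamilton cycle. \qed

\section{Random subgraphs and the Hamiltonicity game}\label{sec:robust}

Both robust results follow from one lemma. Its counting argument is modeled on Karger's use of tree packings \cite{Ka2}. We may assume that $t_0$ is an integer.

\begin{lem}\label{lem:family}
Let $G$ be a $t$-tough graph on $n>2t$ vertices, where $t\ge100t_0$. There is a family $\mathcal F$ of edge sets such that every spanning subgraph meeting all of them is Hamiltonian, and $\sum_{B\in\mathcal F}n^{-C|B|/t}\le1/n$ for an absolute constant $C$.
\end{lem}

\begin{proof}
Consider every set $S$ and every partition of $V\setminus S$ into $c\ge2$ parts, where $|S|\le t_0c$. Put into $\mathcal F$ the set of edges between different parts. A spanning subgraph that meets all these sets is $t_0$-tough, and so is Hamiltonian.

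Fix $S$ and $c$, and put $\kappa=\lfloor t/(100t_0)\rfloor$. We claim that every partition of $V\setminus S$ into $r\ge c$ parts has at least $\kappa r$ crossing edges. If $r\le8\kappa$, then $|S|\le t$, so $G-S$ is $t$-connected and the claim holds. Suppose that $r>8\kappa$ and the claim fails. Then at least $r/2$ parts meet fewer than $4\kappa$ crossing edges each. Among them we can find $i\ge r/(8\kappa)>1$ pairwise non-adjacent parts. Deleting $S$ and their neighbors gives $ti\le|S|+4\kappa i\le(8t_0+4)\kappa i$, a contradiction.

By the matroid base packing theorem, $G-S$ therefore has $\kappa$ edge-disjoint spanning forests with $c-1$ components each. If a partition into $c$ parts has $\beta$ crossing edges, then $\beta\ge\kappa c$, and one of the forests contains at most $\beta/\kappa$ of these edges. The partition is determined by that forest, its crossing edges, and an assignment of the resulting components to the parts. Including the choices of $S$ and $c$, at most $n^{(t_0+4)\beta/\kappa}$ members of $\mathcal F$ have size $\beta$. Summing over $\beta$ proves the lemma.
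\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:random} and \ref{thm:game}]
In both theorems the hypotheses force $t$ to be large. The probability that $G_p$ misses a member of $\mathcal F$ is at most $\sum_{B\in\mathcal F}e^{-p|B|}\le1/n$. For the game, Beck's criterion \cite{Be} says that if $\sum_{B\in\mathcal F}2^{-|B|/b}<1/2$, then the player who claims one edge per round can claim an edge in every member of $\mathcal F$. This inequality holds for $b\le ct/\log n$ with $c$ small enough.
\end{proof}

\section{Concluding Remarks}

We have shown that constant toughness forces a Hamilton cycle, and that the cycle survives random or adversarial sparsification down to a proportion of order $\log n/t$ of the edges. Our constant $t_0$ is enormous, and its least possible value remains open. It is at least $9/4$ by \cite{BBV}.

Theorems \ref{thm:random} and \ref{thm:game} do not contain the theorems of \cite{KLS}, since a graph of minimum degree $n/2$ need only be $1$-tough. They apply instead to host graphs of every density. Theorem \ref{thm:game} has the right order for complete graphs. We do not know whether $\log n$ can be replaced by $\log t$ in general.

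\end{document}
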